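\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\p}{\mathfrak p}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\Cc}{\mathfrak c}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ht}{\operatorname{Ht}}

\begin{document}

\title{Theta Lifting and Local Superrigidity for Complex Hyperbolic Lattices}
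\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the theta lift to show that certain cocompact congruence lattices in $SU(n,1)$, with $n$ large, are locally superrigid up to abelian twists.  For every finite dimensional representation of $SU(n,1)$, the semisimple deformations of its restriction to the lattice are all obtained by twisting the irreducible summands by characters.  The bound on $n$ is independent of the representation, so this answers the semisimple case of a question of Kim, Klingler and Pansu for these lattices.  We also show that the trivial representation, of any rank, has only nilpotent deformations at every level of a $\p$-adic congruence tower.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the deformations of those representations of a complex hyperbolic lattice which are restricted from $SU(n,1)$.  Their first order deformations were studied by Raghunathan \cite{R}, and for particular representations the second order obstruction was analysed in \cite{GM1, KKP, Kl}.  We shall treat all representations at once for a family of arithmetic lattices.  To define the family, let $F \neq \Q$ be a totally real field, $E$ a totally imaginary quadratic extension of $F$, and $\alpha \in \OO_F$ an element which is negative at one real place $v_0$ and positive at the others.  Put $N = n+1$, and let $V$ be the Hermitian space over $E$ with an orthogonal basis $x_0, \dots, x_n$ such that
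\[
(x_0, x_0) = \alpha, \qquad (x_a, x_a) = 1 \quad (1 \le a \le n).
\]
Let $L$ be the $\OO_E$-span of this basis, and $G = SU(V)$.  For a nonzero ideal $\Cc \subset 3\OO_F$, the group
\[
\Gamma_n(\Cc) = \{ \gamma \in G(F) : (\gamma - 1) L \subset \Cc L \}
\]
is a torsion free cocompact lattice in $G(F_{v_0}) = SU(n,1)$.  We regard $E$, $\alpha$ and $\Cc$ as fixed.

Raghunathan proved that if $\Gamma$ is a cocompact lattice and $M$ an irreducible finite dimensional representation of $SU(n,1)$, then $H^1(\Gamma, M) = 0$ unless $M$ is a symmetric power of the standard representation or of its dual.  For lattices of the above type and sufficiently divisible level these exceptions do occur, by the theta series construction of Kazhdan \cite{Ka} and Borel and Wallach \cite[Ch. VIII]{BW}.  There are therefore many first order deformations, and the problem is to decide which of them can be integrated.

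By a deformation of $\rho_0 : \Gamma \to GL_r(\C)$ we shall mean any point of an irreducible component of $\Hom(\Gamma, GL_r(\C))$ passing through $\rho_0$.  This includes all representations sufficiently close to $\rho_0$.  Our main result is the following.

\begin{theorem}
\label{main}
There exists $n_0 = n_0(E, \alpha, \Cc)$ such that the following holds for $\Gamma = \Gamma_n(\Cc)$ whenever $n \ge n_0$.  Let $M_1, \dots, M_s$ be any irreducible finite dimensional representations of $SU(n,1)$.  Then every deformation of $(M_1 \oplus \dots \oplus M_s)|_\Gamma$ has semisimplification
\[
(M_1 \otimes \chi_1) \oplus \dots \oplus (M_s \otimes \chi_s)
\]
for some characters $\chi_i : \Gamma \to \C^\times$.
\end{theorem}

The essential point is that $n_0$ depends neither on $s$ nor on the highest weights of the $M_i$.  The same argument allows us to leave the level unbounded at one prime, in place of the weight.

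\begin{theorem}
\label{tower}
Let $\p$ be a prime of $F$ which does not split in $E$.  There exists $n_0 = n_0(E, \alpha, \Cc, \p)$ such that for all $n \ge n_0$, $k \ge 0$ and $r \ge 1$, every deformation of the trivial representation $\Gamma_n(\Cc \p^k) \to GL_r(\C)$ has nilpotent image.
\end{theorem}

\begin{remark}
One must pass to the semisimplification in Theorem \ref{main}, because a class in $H^1(\Gamma, M)$ deforms $M \oplus \C$ to an extension.  Neither conclusion holds for all lattices.  Both fail for a group which surjects onto a nonabelian free group, and such lattices exist for $n = 2$ and $3$, see \cite{D}.
\end{remark}

\begin{remark}
We use the theorem of Bergeron, Millson and Moeglin \cite{BMM} that cohomology of low degree is spanned by theta lifts.  Its proof relies on the endoscopic classification for unitary groups.
\end{remark}

\subsection{The Question of Kim, Klingler and Pansu}

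Let $\Gamma \subset SU(n,1)$ be a cocompact lattice, and $j$ an embedding of $SU(n,1)$ in a real algebraic group $G'$.  Kim, Klingler and Pansu \cite{KKP} ask whether $j|_\Gamma$ has deformations other than those obtained by conjugating and by twisting with homomorphisms to the centraliser of $j$.  Goldman and Millson \cite{GM1} had shown that there are none for the standard embedding in $SU(n+1,1)$.  This is proved in \cite{KKP} for $Sp(n,1)$, $U(2n,2)$ and $SO(4n,4)$, and Klingler \cite{Kl} gives a Hodge theoretic criterion covering further cases.  These results hold for every cocompact lattice, but only for special $j$, where the cup product has a positivity property.  Theorem \ref{main} makes the opposite trade.  For the lattices $\Gamma_n(\Cc)$ it determines the semisimple deformations for every $j$, up to conjugacy in a linear group containing $G'$.  In particular, we have

\begin{cor}
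Let $\Gamma$ be as in Theorem \ref{main}, let $G'$ be any connected semisimple real algebraic group with $\dim G' > \dim SU(n,1)$, and let $j : SU(n,1) \to G'$ be any homomorphism of Lie groups.  Then no homomorphism $\Gamma \to G'$ sufficiently close to $j|_\Gamma$ has Zariski dense image.
\end{cor}

Indeed, after embedding $G'$ in $GL_r(\C)$ such a homomorphism would be semisimple, and so the derived group of its Zariski closure would be a quotient of $SL_N$.  Margulis has asked whether some lattices in $SU(n,1)$ are superrigid, see \cite[\S 3.2]{Fi}.  Theorem \ref{main} is a local statement of this kind.  It gives no information on components of the representation variety which contain no representation of $SU(n,1)$, nor on non-congruence subgroups.

The proofs rest on an approximate formula for the intersection number of four classes of degree one.  We show that it is given by Wick's formula up to an error which is a sum of two tensors.  One of these is a small operator for one way of pairing off the four classes, and the other is small for both of the remaining ways.  The Jacobi identity relates the three pairings, and this is enough to control solutions of the obstruction equation in matrices of any size.  The comparison of three pairings is familiar from the conformal bootstrap, as applied to hyperbolic surfaces in \cite{KMP}.

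Section \ref{review} recalls the oscillator representation and the Siegel--Weil formula.  In section \ref{classes} we construct the first cohomology by theta lifting, and reduce both theorems to the approximate formula, which is proved in section \ref{proof}.

\section{Review of the Oscillator Representation}
\label{review}

We assume from now on that $n \ge 7$.  Places of $F$ and $E$ will be denoted by $u$ and $w$, and $\A$ is the ring of adeles of $F$.  We write $[G]$ for $G(F) \backslash G(\A)$, and similarly for other groups, and give these quotients measure one.

\subsection{Theta Functions}

Let $\psi$ be the standard character of $\A/F$, and fix a nonzero $\delta \in \OO_E$ with $\bar\delta = -\delta$.  For a nondegenerate Hermitian space $W$ over $E$, we give $V \otimes_E W$ the symplectic form $\langle \,, \rangle = \tr_{E/F}( \delta (\,,) \otimes (\,,))$.  Let $(\omega, S_W)$ be the smooth irreducible representation of its adelic Heisenberg group with central character $\psi$, so that
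\[
\omega(x) \omega(y) = \psi( \tfrac12 \langle x, y \rangle ) \omega(x+y).
\]
We realise $S_W$ as a space of functions on the quotient of the Heisenberg group by its rational points, with the $L^2$ norm, and let $\Theta$ be evaluation at the identity.  Then $S_W \otimes S_{W'}$ is dense in $S_{W \oplus W'}$ and $\Theta$ is multiplicative, $S_{-W}$ is the complex conjugate of $S_W$, and an isometry $\gamma : W \to W'$ induces a unitary map $\gamma : S_W \to S_{W'}$ preserving $\Theta$.  The space $S_W$ is a tensor product over the places $u$ and the basis vectors $x_a$.  By the Stone--von Neumann theorem, $\gamma$ factorises in the same way.

A choice of splitting \cite{Ku} gives commuting actions of $U(V)(\A)$ and $U(W)(\A)$ on $S_W$, under which the rational points preserve $\Theta$.  As $G(\A)$ has no nontrivial characters, its action is independent of the choice and compatible with the operations above.  We put $\Theta_\Phi(g) = \Theta( \omega(g) \Phi)$.

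A Lagrangian of $W$ is a totally isotropic $E$-subspace of half the dimension, and $W$ is split if it has one.  A Lagrangian $\LL$ defines a $G(\A)$-invariant functional
\[
I_\LL(\Phi) = \int_{[V \otimes \LL]} \Theta( \omega(x) \Phi) \, dx,
\]
which is evaluation at $0$ in the corresponding Schr\"odinger model.  It is a product of local functionals $I_{\LL, u}$.  If $W = W' \oplus W''$ and $\LL$ is the graph of an isometry $\gamma : W' \to -W''$, then
\begin{equation}
\label{graph}
I_\LL( \Phi' \otimes \Phi'') = \langle \gamma \Phi', \overline{\Phi''} \rangle_{L^2}.
\end{equation}

\subsection{The Siegel--Weil Formula}

We shall need the formula for the special unitary group, and without assuming that $W$ is split.

\begin{lemma}
\label{SW}
If $W$ has dimension $2$, $4$ or $6$ and is split at $v_0$, then
\[
\int_{[G]} \Theta_\Phi(g) \, dg = \sum_\LL I_\LL(\Phi).
\]
The sum is over the Lagrangians of $W$, and converges absolutely.
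\end{lemma}

\begin{proof}
Let $m = \dim W$.  As $m$ is even we may use the splitting over $U(V)$ attached to the trivial character.  By Fourier expansion on $[U(1)]$, the left hand side is the sum over characters $\xi$ of $[U(1)]$ of
\[
\int_{[U(V)]} \Theta_\Phi(g) \xi( \det g) \, dg.
\]
Suppose that this functional is nonzero.  At a finite place $u$ which splits in $E$, the group $GL_N(F_u)$ acts on Schwartz functions on $N \times m$ matrices by $|\det g|^{-m/2} \phi(g^{-1} x)$.  The orbit of a matrix of rank $i$ carries an equivariant distribution only for the character $|\det|^{i - m/2}$, because $i < N$ and the determinant is surjective on the stabiliser.  As $\xi_u$ is unitary, the localisation principle \cite[\S 6]{BZ} gives $\xi_u = 1$.  The Hecke character $z \mapsto \xi(z / \bar z)$ of $E$ is therefore trivial at a set of primes of density one, and so $\xi = 1$.

It follows that the trivial representation of $U(V)(F_u)$ is a quotient of $S_{W,u}$ for every $u$.  If $u$ is finite and nonsplit, the conservation relation \cite{SZ} says that it first occurs in the nonsplit Witt tower in dimension $2N+2$, so $W_u$ is split.  If $u \neq v_0$ is real and $W_u$ has signature $(p,q)$, then as $p, q < N$ the group $U(N)$ acts on the $SU(N)$-invariants of the Fock space by $\det^{\pm (p-q)/2}$, and so $p = q$.  Hence $W$ is split everywhere locally, and so is split.  Both sides of the formula therefore vanish when $W$ is not split.  When $W$ is split only $\xi = 1$ contributes, and the identity is Weil's theorem \cite[Th\'eor\`eme 5]{W} in the convergent range $N > m$.
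\end{proof}

\section{Construction of Cohomology Classes}
\label{classes}

\subsection{Notation and Definitions}

We shall prove the two theorems together, by distinguishing a place $v$ of $F$ and an integer $k \ge 0$.  In the case of Theorem \ref{main} we let $v = v_0$ and $\Gamma = \Gamma_n(\Cc)$, and let $\cA$ be the algebra of regular functions on the complexification $SL_N(\C)$ of $SU(n,1)$.  As in Hain's theory of relative completion \cite{Ha}, we consider the graded commutative algebra
\[
H^*(\Gamma, \cA) = \bigoplus_M H^*(\Gamma, M^*) \otimes M,
\]
where $M$ runs over the irreducible representations.  We let $H$ be the part of $H^1(\Gamma, \cA)$ in which $M$ or $M^*$ is a symmetric power of degree at most $k$.  In the case of Theorem \ref{tower} we let $v = \p$, $\Gamma = \Gamma_n(\Cc \p^k)$, $\cA = \C$ and $H = H^1(\Gamma, \C)$.  In both cases $H$ is finite dimensional, and $K$ denotes the closure of $\Gamma$ in $G(\A_f)$.  By strong approximation, $K$ is the principal congruence subgroup of the corresponding level.

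Let $\Omega$ be an invariant K\"ahler form on the ball, to be normalised in section \ref{intersection}.  For $\eta \in H^{2i}(\Gamma, \cA)$ we define $\int \eta$ by projecting to $H^{2i}(\Gamma, \C)$, multiplying by $\Omega^{n-i}$, and dividing by the class of $\Omega^n$.  We put $B(\eta, \eta') = \int \eta \eta'$ for $\eta, \eta' \in H$.

Let $W$ be a Hermitian line.  The complexification of $(V \otimes W)_{v_0}$ is the sum of two eigenspaces $V^+$ and $V^-$ for the action of $E$.  These are Lagrangian and stable under $SU(n,1)$, and have bases $x_a^\pm$.  We label them so that in the Fock model $\C[z_0, \dots, z_n]$ of $S_{W, v_0}$ we have, up to scalars,
\[
x_a^+ = z_a, \quad x_a^- = \partial_a \quad (a \ge 1), \qquad x_0^+ = \partial_0, \quad x_0^- = z_0.
\]
Let $\g$ be the Lie algebra of $SU(n,1)$, and $K_\infty$ the stabiliser of the line through $x_0$.  The differential on $(\g, K_\infty)$-cochains with values in the Fock model is $\sum_{a \ge 1} ( z_0 z_a \epsilon_a - \partial_0 \partial_a \bar\epsilon_a)$.  Here the $\epsilon_a$ are a unitary coframe, of type $(1,0)$ or $(0,1)$ according to the sign of $W$ at $v_0$.  The cochain
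\[
\varphi_W = \sum_{a \ge 1} z_a \epsilon_a
\]
is therefore closed.  Because the Weyl algebra acts equivariantly, $s \mapsto s \varphi_W$ is a cocycle with coefficients in $\Sym^i(V^+)^*$ for every $i$.  This way of introducing coefficients is taken from Funke and Millson \cite{FM}.  The following lemma says that, in cohomology, $\varphi_W$ behaves like a vacuum vector for $V^-$.

\begin{lemma}
\label{exact}
The cocycle $y \mapsto y \varphi_W$, with coefficients in $(V^-)^*$, is exact.
\end{lemma}

\begin{proof}
The $0$-cochain with $x_0^- \mapsto 1$ and $x_a^- \mapsto 0$ for $a \ge 1$ is $K_\infty$-equivariant.  Its differential sends $x_0^-$ to $z_0 \varphi_W$ and $x_a^-$ to a multiple of $\epsilon_a$.  After subtracting a multiple of this, our cocycle sends $x_0^-$ to $0$ and $x_a^-$ to $c \epsilon_a$.  The differential of the result sends $x_a^-$ to $c \sum_b z_0 z_b \epsilon_b \wedge \epsilon_a$, so $c = 0$.
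\end{proof}

Given $\phi \in S_{W,f}$, we tensor the cocycle $s \mapsto s \varphi_W$ with $\phi$ and with the vacuum vectors at the other real places, and apply $\Phi \mapsto \Theta_\Phi$.  This gives a class with coefficients in $\Sym^i(V^+)^*$ on a congruence subgroup, which we call a theta class.  Let $P_W = \bigoplus_{i \le k} \Sym^i(V^+)$ if $v = v_0$, and $P_W = \C$ otherwise.  We obtain a linear map
\[
\theta : P_W \otimes S_{W,f}^K \longrightarrow H.
\]
The group $E^1 = U(W)(F)$ acts on each $\Sym^i(V^+) \varphi_W$ and on the vacuum vectors by scalars.  It therefore acts on $P_W \otimes S_{W,f}^K$, and $\theta$ is invariant under this action.

\subsection{Surjectivity of the Theta Lift}

We shall use two results on congruence subgroups $\Gamma'$ of $G(F)$.

\begin{itemize}
\item[(a)] $H^1(\Gamma', \C)$ is spanned by theta classes \cite[\S 7]{BMM}.
\item[(b)] Every class in $H^2(\Gamma', \C)$ becomes a sum of products of classes of degree one on a smaller congruence subgroup.  This is deduced from \cite{BMM} for $n \ge 4$ by Stover and Toledo \cite[\S 3]{ST}, who attribute the argument to Bergeron.
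\end{itemize}

We must extend (a) to nontrivial coefficients.

\begin{lemma}
\label{surj}
$H$ is the sum of the images of $\theta$, as $W$ runs over the Hermitian lines.
\end{lemma}

\begin{proof}
The Fock space at $v_0$ of a line is a sum of inequivalent irreducible representations.  Let $\pi_i$ be the one containing $z_1^{i+1}$.  The irreducible unitary representations with cohomology in degree one are these $\pi_i$, for $i \ge 0$ and the two signs of $W$.  The coefficients are $M^*$ with $M = \Sym^i(V^+)$, and the cohomology is one dimensional; see \cite[VI.4, VIII.2]{BW}.  It is spanned by our cocycle, because $\pi_i$ and $M$ have no $K_\infty$-type in common.  Let $L^2_\theta$ be the closed span of the functions $\Theta_\Phi$ with $\dim W = 1$.  By Matsushima's formula and averaging over $K$, it suffices to rule out an irreducible $\pi \subset L^2([G])$ which is $\pi_i$ at $v_0$, trivial at the other real places, and orthogonal to $L^2_\theta$.

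Suppose that $\pi$ exists, and let $\beta$ be a nonzero class with coefficients in $M^*$ coming from it.  Let $\eta$ be a nonzero theta class with coefficients in $M$.  By the hard Lefschetz theorem there are classes $\beta'$ and $\eta'$ of degree one, with the dual coefficients, such that $\int \beta \beta'$ and $\int \eta \eta'$ are nonzero.  We now translate, as in the study of cup products in \cite{V}.  Let $g \to \infty$ in $G(F_u)$ for a split place $u$.  By the Howe--Moore theorem, in the limit we may replace the $\End(M)$-valued cocycles $\beta \wedge \beta'$ and $g(\eta \wedge \eta')$ by their means over $[G]$.  As $H^2(\g, K_\infty; \End(M))$ is spanned by $\Omega$, this gives
\[
\int (\beta \cdot g \eta)( \beta' \cdot g \eta') \longrightarrow \pm \frac{1}{\dim M} \int \beta \beta' \int \eta \eta' \neq 0,
\]
where each bracket is contracted to a class with trivial coefficients.  Applying (b) and (a) to the second bracket, we see that $\beta$ pairs nontrivially with a product of three theta classes.  Hence there are $W$ of dimension three, $\Phi \in S_W$ which is a Fock polynomial at the real places, and $\xi \in \pi$, such that
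\[
f(h) = \int_{[G]} \Theta( \omega(g,h) \Phi) \overline{\xi(g)} \, dg
\]
is a nonzero function on $[U(W)]$.

If $l \subset W$ is an isotropic line, we compute the constant term of $f$ along its stabiliser in the mixed model.  As $V$ is anisotropic, it is the inner product of $\xi$ with a theta function for the line $l^\perp / l$, and so vanishes.  Therefore $f$ is cuspidal.  Put $\xi'(g) = \int_{[U(W)]} \Theta( \omega(g,h) \Phi) \overline{f(h)} \, dh$, so that $\langle \xi', \xi \rangle = \| f \|^2 \neq 0$.  Lemma \ref{SW} for $W \oplus -W$ gives the Rallis inner product formula as in \cite{Li}, and hence
\[
| \langle g \xi', \xi' \rangle | \le \| f \|^2 \int_{U(W)(\A)} | \langle \omega(g,h) \Phi, \Phi \rangle | \, dh.
\]
Let $g \in SU(n,1)$ and $h_{v_0}$ have largest singular values $e^r$ and $e^t$.  The standard bound for matrix coefficients of Fock polynomials shows that the factor at $v_0$ in the integrand is
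\[
\ll e^{-|r+t| - r - |r-t|} e^{-(n-1)t} \le e^{-3r} e^{-(n-1)t}.
\]
The integral converges, and so $\langle g \xi', \xi' \rangle \ll e^{-3r}$.  Haar measure on $SU(n,1)$ grows like $e^{2nr}$, so if $n/3 < m < n$ then the $m$th tensor power of the representation generated by $\xi'$ is tempered.  Consequently $\pi_i^{\otimes m}$ is tempered, and its $K_\infty$-finite matrix coefficients are $\ll (1+r) e^{-nr}$ by \cite{CHH}.  However, the coefficient of $z_2^{i+1}$ along the split torus in the plane of $x_0$ and $x_1$ is a multiple of $(\cosh r)^{-1}$.  This is a contradiction.
\end{proof}

\subsection{Reduction to a Fourth Moment Estimate}

If $H$ has an inner product, $\kappa$ is a $4$-linear form on $H$, and $j \in \{2,3,4\}$, we let $\| \kappa \|_j$ be the operator norm of $\kappa$ as a bilinear form on the Hilbert space $H \otimes H$, when the first and $j$th variables are grouped together.  We shall prove the following in section \ref{proof}.

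\begin{prop}
\label{wick}
If $n$ is sufficiently large, independently of $k$, then $H$ has an inner product with the following properties.
\begin{itemize}
\item[(i)] For every $\eta \in H$, the functional $B(\eta, \cdot)$ has norm at least $\| \eta \|$.
\item[(ii)] Writing $B_{ij} = B(\eta_i, \eta_j)$, we have
\[
\int \eta_1 \eta_2 \eta_3 \eta_4 = B_{12} B_{34} - B_{13} B_{24} + B_{14} B_{23} + (\kappa' + \kappa'')( \eta_1, \eta_2, \eta_3, \eta_4),
\]
where $\| \kappa' \|_2$, $\| \kappa'' \|_3$ and $\| \kappa'' \|_4$ are at most $1/2$.
\end{itemize}
\end{prop}

Assume this for the rest of the section, and let $\{ \eta_a \}$ be an orthonormal basis of $H$.

\begin{prop}
\label{nilp}
If matrices $X_a \in M_r(\C)$ satisfy
\begin{equation}
\label{MC}
\sum_{a,b} \eta_a \eta_b \otimes [X_a, X_b] = 0 \quad \text{in } H^2(\Gamma, \cA) \otimes M_r(\C),
\end{equation}
then the Lie algebra $\n$ which they generate is nilpotent.
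\end{prop}

\begin{proof}
We first show that the $X_a$ can be simultaneously triangularised.  This property depends only on the traces of words in them.  Following Kempf and Ness \cite{KN}, we may therefore replace $(X_a)$ by a point of minimal Hilbert--Schmidt norm in the closure of its conjugacy class.  Equation (\ref{MC}) still holds, and minimality gives $\sum_a [X_a, X_a^*] = 0$.  Put
\[
Q = \sum_{a,b} \| [X_a, X_b] \|^2, \qquad Q' = \sum_{a,b} \| [X_a, X_b^*] \|^2.
\]
By the Jacobi identity,
\begin{equation}
\label{jacobi}
\tr( [X_a, X_b] [X_c, X_d]^* ) = \tr( [X_a, X_c^*] [X_d^*, X_b] ) + \tr( [X_a, X_d^*] [X_b, X_c^*] ).
\end{equation}
Setting $(c,d) = (a,b)$ and summing gives $Q = Q'$.

Let $\{ \eta^a \}$ be the basis with $B(\eta_a, \eta^b) = \delta_{ab}$.  By (i), the map $\eta_a \mapsto \eta^a$ has norm at most one.  Applying $\int$ to (\ref{MC}) gives $\sum B(\eta_a, \eta_b) [X_a, X_b] = 0$.  If we multiply (\ref{MC}) by $\eta^c \eta^d$ and apply (ii), we therefore obtain
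\[
2 [X_c, X_d] = \sum_{a,b} (\kappa' + \kappa'')( \eta_a, \eta_b, \eta^c, \eta^d) [X_a, X_b],
\]
and hence
\[
2Q = \sum_{a,b,c,d} (\kappa' + \kappa'')( \eta_a, \eta_b, \eta^c, \eta^d) \tr( [X_a, X_b] [X_c, X_d]^* ).
\]
By Cauchy--Schwarz, $\kappa'$ contributes at most $\| \kappa' \|_2 Q$.  After substituting (\ref{jacobi}), we see in the same way that $\kappa''$ contributes at most $( \| \kappa'' \|_3 + \| \kappa'' \|_4 ) Q'$.  Thus $2Q \le 3Q/2$, so the $X_a$ commute, as required.

We have shown that every solution of (\ref{MC}) generates a solvable algebra $\n$.  Suppose that its lower central series terminates at $\n_\infty \neq 0$.  By Lie's theorem, after passing to a quotient we may assume that $\n_\infty = \C e$, and $\n$ acts on $e$ by a nonzero character $\lambda$.  Choose $h$ with $\lambda(h) = 1$.  The generalised kernel of $\operatorname{ad} h$ is a subalgebra complementary to $\C e$, and dividing by its intersection with $\ker \lambda$ maps $\n$ onto $\C h + \C e$.  If $X_a$ has image $p_a h + q_a e$, the vectors $(p_a)$ and $(q_a)$ are independent and $\sum (p_a q_b - p_b q_a) \eta_a \eta_b = 0$.  The matrices $\left( \begin{smallmatrix} 0 & p_a \\ q_a & 0 \end{smallmatrix} \right)$ then satisfy (\ref{MC}) and generate $\mathfrak{sl}_2$, which is impossible.
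\end{proof}

We now deduce Theorems \ref{main} and \ref{tower}.  Let $\rho_0$ be the given representation of $SU(n,1)$, which is trivial in the case of Theorem \ref{tower}, and let $\rho$ be a deformation of $\rho_0|_\Gamma$.  There is a family of representations over a smooth connected affine curve $C$ which contains both.  Expanding it at $\rho_0$ gives $\rho_t : \Gamma \to GL_r( \C[[t]])$.  In the case $v = v_0$, we take $k$ so large that $H^1(\Gamma, \End \rho_0) = (H \otimes \End \rho_0)^{SU(n,1)}$.

We use the theorem of Goldman and Millson in the following form; see \cite{GM2} and \cite[\S\S 2--3]{Si}.  If $\mathfrak u$ is a pronilpotent Lie algebra in the category of representations of $SU(n,1)$, then the de Rham complex of the ball quotient with coefficients in $\mathfrak u$ is formal, naturally in $\mathfrak u$.  As a result, conjugacy classes of lifts of $\Gamma$ to $\exp(\mathfrak u) \rtimes SU(n,1)$ correspond naturally to conjugacy classes of $x \in H^1(\Gamma, \mathfrak u)$ with $[x,x] = 0$.  Taking $\mathfrak u = t M_r(\C[[t]])$, we see that $\rho_t$ corresponds to an invariant element $x = \sum \eta_a \otimes X_a$ satisfying (\ref{MC}).  By naturality, after conjugating we have
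\[
\rho_t(\gamma) \in \exp( \n \cap \mathfrak u) \rho_0(\gamma), \qquad \gamma \in \Gamma,
\]
where $\n$ is the Lie algebra over $\C((t))$ generated by the $X_a$.  It is normalised by $SU(n,1)$, and is nilpotent of class at most $r^2$ by Proposition \ref{nilp} and the Nullstellensatz.

If $\rho_0$ is trivial, it follows that $\rho_t(\Gamma)$ is nilpotent of class at most $r^2$.  This is a closed condition on $C$, which proves Theorem \ref{tower}.  In the case of Theorem \ref{main}, take a composition series for the Lie algebra spanned by $\n$ and $d\rho_0(\g)$ over an algebraic closure of $\C((t))$.  The solvable ideal $\n$ acts on each factor by scalars, so
\[
\tr \rho_t = \sum_i \chi_i \cdot \tr M_i
\]
for characters $\chi_i$ of $\Gamma$ with values in this field.  Each $\chi_i(\gamma)^{\pm 1}$ is a constant multiple of an eigenvalue of $\rho_t(\gamma^{\pm 1})$, and so is integral over $\C[C]$.  We may therefore specialise the identity at $\rho$, which proves Theorem \ref{main}.

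\section{Application of the Siegel--Weil Formula}
\label{proof}

It remains to prove Proposition \ref{wick}.  All constants and lattices chosen in this section are independent of $n$ and $k$.

\subsection{Intersection Numbers}
\label{intersection}

We first show that the intersection numbers of theta classes may be estimated as if $V$ were definite at $v_0$.  Let $V^\flat$ be the positive definite space obtained from $V_{v_0}$ by changing the sign of $(x_0, x_0)$.  For any $W$, the complexification of $(V \otimes W)_{v_0}$ is $(V \otimes W) \oplus (\bar V \otimes \bar W)$.  Negating $x_0$ in the second summand identifies it symplectically with the complexification of $V^\flat \otimes W_{v_0}$, and preserves the complexification of $V \otimes \LL$ for every subspace $\LL$.  If $W$ is a line, this identifies $\Sym(V^+)$ with the Fock space of $V^\flat \otimes W_{v_0}$, and we give $P_W$ the resulting inner product.  For a Lagrangian $\LL$, let $I_\LL^\flat$ be obtained from $I_\LL$ by replacing its factor at $(v_0, x_0)$ with the complex conjugate.  It is defined up to a scalar of modulus one.  We evaluate it on the spaces $P_W \otimes S_{W,f}$ by inserting vacuum vectors at the other real places.

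\begin{lemma}
\label{moments}
Let $m = 2$ or $4$, let $W = W_1 \oplus \dots \oplus W_m$ be a sum of lines, and let $\Phi_i \in P_{W_i} \otimes S^K_{W_i,f}$.  Then
\[
\int \theta(\Phi_1) \cdots \theta(\Phi_m) = \sum_{\LL \subset W} J_\LL( \Phi_1 \otimes \dots \otimes \Phi_m),
\]
where $J_\LL$ is $I^\flat_\LL$ times a scalar of modulus one.  If $\LL = l \oplus l'$ with $l \subset W_1 \oplus W_j$ and $l'$ in the sum of the other two lines, then $J_\LL = \pm J_l \otimes J_{l'}$, with the sign of the corresponding permutation.
\end{lemma}

\begin{proof}
Let $\varphi = \varphi_{W_1} \wedge \dots \wedge \varphi_{W_m}$.  If $W$ is not split at $v_0$ then $\varphi \wedge \Omega^{n - m/2} = 0$ by its type, and both sides vanish.  Otherwise, let $\cW$ be the Weyl algebra of $(V \otimes W)_{v_0}$, and let $D \mapsto D^\natural$ be its projection to the $SU(n,1)$-invariants.  We write $V^\pm$ for the sums of the corresponding spaces for the $W_i$.  For a Lagrangian $\LL$ of $W_{v_0}$, define a functional $\lambda_\LL$ on $\cW$ by
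\[
I_{\LL, v_0}( D^\natural \varphi) \wedge \Omega^{n - m/2} = \lambda_\LL(D) \Omega^n.
\]
By Lemma \ref{SW}, the formula holds if $J_\LL$ is $I_\LL$ with its factor at $v_0$ replaced by the restriction of $\lambda_\LL$ to $\Sym(V^+)$.

The functional $\lambda_\LL$ vanishes on $(V \otimes \LL) \cW$, because this ideal is stable under $SU(n,1)$ and $I_{\LL, v_0}$ is invariant under $V \otimes \LL$.  It also vanishes on $\cW V^-$.  Indeed, an invariant element $D$ of $\cW V^-$ lifts to an invariant element of $\cW \otimes V^-$, so $D \varphi$ is exact by Lemma \ref{exact}.  Its image under $I_{\LL, v_0}$ is then the differential of an invariant form on the ball, which is zero.  As $\LL$ meets no definite subspace, $(V \otimes \LL)_\C$ is complementary to $V^-$.  By the Poincar\'e--Birkhoff--Witt theorem, a functional on $\cW / \cW V^- = \Sym(V^+)$ which is killed by $V \otimes \LL$ is therefore determined by its value at $1$.  Hence $\lambda_\LL = c(\LL) I^\flat_{\LL, v_0}$ for a scalar $c(\LL)$.

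The group $U(m/2) \times U(m/2)$ acts transitively on the Lagrangians of $W_{v_0}$, and both $\varphi$ and the vacuum are eigenvectors for it.  It follows that $|c(\LL)|$ is independent of $\LL$.  If $m = 2$, then (\ref{graph}) shows that $I_{\LL, v_0}(\varphi)$ is a nonzero multiple of $\sum \epsilon_a \wedge \bar\epsilon_a$.  It is thus equal to $\lambda_\LL(1) \Omega$, and we normalise $\Omega$ so that $|c| = 1$ in this case.  If $m = 4$ and $\LL = l \oplus l'$, we then have $\lambda_\LL(1) = \pm \lambda_l(1) \lambda_{l'}(1)$, and so $\lambda_\LL = \pm \lambda_l \otimes \lambda_{l'}$.  This proves the last assertion, and shows that $|c| = 1$ for $m = 4$ as well.
\end{proof}

\subsection{The Second Moment}

We next choose a space of vectors which $\theta$ maps isomorphically to $H$.  Bounds for the level of a theta lift may be found in \cite[Ch. 5]{MVW} and \cite{Co}, but we need one which is uniform in $n$.

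\begin{lemma}
\label{level}
There is a finite list of Hermitian lines $W$ with $\OO_E$-lattices $\Lambda \subset W$, and for each member of the list a subspace $R \subset P_W \otimes S_{W,f}^K$, with the following properties.
\begin{itemize}
\item[(1)] The vectors of $R$ are fixed by $\omega( x_a \otimes y)$ for all $a \ge 1$, finite $u \neq v$, and $y \in \Lambda_u$.
\item[(2)] If $n$ is large then $\theta : \bigoplus R \to H$ is an isomorphism.  Proposition \ref{wick}(i) holds for the inner product transported from the orthogonal sum $\bigoplus R$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Sigma$ consist of $v$ and the places dividing $2 \alpha \delta^2 \Cc$ or the discriminant of $E$.  Fix a line $W$.  We shall define a subspace $R_u \subset S_{W,u}^{K_u}$ for every finite $u$.

If $u$ is nonsplit, we take $R_u = S_{W,u}^{K_u}$.  Suppose that $u \neq v$, and let $e \in L_u$ be a nonzero isotropic vector.  The transvection $x \mapsto x + b \delta^{-1} (x,e) e$ lies in $K_u$ for all $b$ in a fixed nonzero ideal $\mathfrak b_u$, which is $\OO_u$ if $u \notin \Sigma$.  Consider the mixed model attached to $e$, which consists of vector valued functions of $y \in W_u$.  The transvection acts as multiplication by $\psi( \pm b (y,y))$, and $e \otimes W_u$ acts by the characters of $W_u$.  A vector of $R_u$ is therefore supported on
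\[
Y_u = \{ y : \psi( \mathfrak b_u (y,y)) = 1 \},
\]
which is a lattice because $W_u$ is anisotropic.  Hence $R_u$ is fixed by $e \otimes Y_u^\perp$ for every such $e$.

If $u \notin \Sigma$ and $W_u$ has no self-dual lattice, then $Y_u^\perp$ is not integral.  Taking isotropic $e, e' \in L_u$ with $(e,e') = 1$, we find two operators fixing $R_u$ whose commutator is a nontrivial scalar, so that $R_u = 0$.  This leaves finitely many isometry classes of $W$.  For $a \ge 1$, the vector $x_a$ lies in a sublattice with three orthonormal basis vectors, which is isotropic at $u$.  A fixed multiple $c_u x_a$ is therefore a sum of isotropic vectors of $L_u$, and $R_u$ is fixed by $x_a \otimes \Lambda_u$ for a fixed lattice $\Lambda_u$.  If $u \notin \Sigma$ we may take $c_u = 1$ and $\Lambda_u$ self-dual, because a self-dual plane is then hyperbolic.

If $u$ is split, a basis vector of $W$ identifies $S_{W,u}$ with the Schwartz space of $F_u^N$.  The group $K_u$ acts linearly, and lies between $SL_N(\OO_u)$ and its principal congruence subgroup of level $\alpha \Cc$.  The torus $T = U(W)$ acts through $T(F_u) = F_u^\times$ by normalised dilations.  Let $R_u$ be spanned by the characteristic function of $\OO_u^N$, together with the $K_u$-invariant functions of integral zero supported on its primitive vectors.  These functions are supported on $\OO_u^N$ and periodic modulo $\alpha \Cc$, so we again obtain a lattice $\Lambda_u$.  The dilates of $R_u$ span $S_{W,u}^{K_u}$.  If $t$ has valuation $m \neq 0$ and $q_u$ is the order of the residue field, then
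\begin{equation}
\label{dilate}
| \langle t \phi, \phi' \rangle | \le q_u^{-N|m|/2} \| \phi \| \| \phi' \|, \qquad \phi, \phi' \in R_u,
\end{equation}
because only the characteristic functions contribute.

The space $R_f = \bigotimes R_u$ is stable under the maximal compact subgroup $U$ of $T(\A_f)$.  Let $\mu = E^1 \cap U$ be the group of roots of unity, and let $t_1, \dots, t_h$ represent $E^1 \backslash T(\A_f) / U$.  Our list consists of the pairs $(W, t_i \Lambda)$, with the spaces
\[
R = (P_W \otimes t_i R_f)^\mu.
\]
We make conjugate choices for $W$ and $-W$.  Property (1) is clear.  As $\theta$ is invariant under $E^1$ and the translates of $R_f$ by $T(\A_f)$ span $S_{W,f}^K$, Lemma \ref{surj} shows that $\bigoplus R \to H$ is surjective.

By Lemma \ref{moments}, $B$ pairs $W$ only with $-W$, and there it is a sum over the graphs of the elements $t \in E^1$.  Consider the spaces indexed by $i$ and $j$.  The terms with $t t_i t_j^{-1} \in U$ are those with $i = j$ and $t \in \mu$, and by (\ref{graph}) they give $|\mu|$ times a unitary pairing.  By (\ref{dilate}), the remaining terms have total norm at most
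\[
|\mu| \Big( \prod_{u \text{ split}} \Big( 1 + 2 \sum_{m \ge 1} q_u^{-Nm/2} \Big) - 1 \Big),
\]
which tends to zero as $n \to \infty$.  As $|\mu| \ge 2$, this gives the lower bound for $B$ on $\bigoplus R$, and with it the injectivity of $\theta$.
\end{proof}

\subsection{The Fourth Moment}

We now prove Proposition \ref{wick}(ii).  As the list in Lemma \ref{level} is fixed, we may assume that the $i$th variable lies in a single space $R_i$, with data $(W_i, \Lambda_i)$, provided we show that the three norms tend to zero as $n \to \infty$.  Call a Lagrangian $\LL$ of $W_1 \oplus \dots \oplus W_4$ generic if it meets none of the planes $W_i \oplus W_j$.  If $\LL$ meets $W_i \oplus W_j$ in a line $l$, then $\LL \subset l^\perp$, and so $\LL = l \oplus l'$ with $l'$ in the complementary plane.  This happens for at most one pairing of the indices, because isotropic lines in $W_1 \oplus W_i$ and $W_1 \oplus W_j$ are not orthogonal when $i \neq j$.  By Lemma \ref{moments}, the Lagrangians which are not generic therefore contribute exactly
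\[
B_{12} B_{34} - B_{13} B_{24} + B_{14} B_{23}.
\]

Fix a basis vector in each $W_i$, of norm $d_i \in F^\times$.  A generic $\LL$ has nonzero Pl\"ucker coordinates $p_{ij} \in E$.  We use normalised absolute values on $E$, and write $|\cdot|_w$ also for the largest absolute value of the entries of a vector or matrix.  Put $\Ht(\LL) = \prod_w |p|_w$.  We continue to denote the unique place of $E$ above $v$ by $v$.

\begin{lemma}
\label{local}
For generic $\LL$ and $j \in \{2,3,4\}$ there is a number $b_j(\LL) \le 1$, independent of $n$ and $k$, such that $\| J_\LL \|_j \le b_j(\LL)^n$ on $R_1 \otimes \dots \otimes R_4$ and
\[
b_j(\LL) \ll \left( \Ht(\LL) \frac{ |p_{1j}|_v }{ |p|_v } \right)^{-1/4}.
\]
Moreover, $b_j(\LL) < 1$ if $W_1 \oplus W_j$ is indefinite at a real place other than $v$.
\end{lemma}

\begin{proof}
Let $W' = W_1 \oplus W_j$ and let $W''$ be its complement, with lattices $\Lambda'$ and $\Lambda''$ given by the sums of the $\Lambda_i$.  Then $\LL$ is the graph of an isometry $\gamma : W' \to -W''$.  By (\ref{graph}) and Lemma \ref{moments}, $J_\LL$ is a tensor product of unitary pairings indexed by the pairs $(u, x_a)$.  For $u \neq v$ and $a \ge 1$, our vectors are fixed by $\Lambda'_u$ or $\Lambda''_u$ in this factor if $u$ is finite, and are the vacuum if $u$ is real.  Let $b_{j,u} \le 1$ be the norm of the local pairing on these subspaces, which does not depend on $a$, and put $b_j = \prod_{u \neq v} b_{j,u}$.  Bounding all other factors by one gives $\| J_\LL \|_j \le b_j^n$.

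Let $u$ be finite, and let $P'$ and $P''$ be the projections to the vectors fixed by $\gamma \Lambda'_u$ and $\Lambda''_u$.  We may assume that both are nonzero.  Then $P'$ is the average of $\omega(x)$ over $\gamma \Lambda'_u$, and $P'' \omega(x) P'' = 0$ unless $x \in (\Lambda''_u)^\perp$.  Therefore
\begin{equation}
\label{bu}
b_{j,u}^2 = \| P'' P' P'' \| \le [ \gamma \Lambda'_u : \gamma \Lambda'_u \cap (\Lambda''_u)^\perp ]^{-1} \le C_u \prod_{w | u} \max( 1, |\gamma|_w )^{-1},
\end{equation}
where $C_u = 1$ for almost all $u$.

Let $u$ be real.  If $W'$ is definite at $u$ then $\gamma$ is bounded and $b_{j,u} = 1$.  Otherwise, the entries of $\gamma$ in orthonormal bases have moduli $\cosh t$ and $\sinh t$, and the inner product of the two Gaussians has modulus $b_{j,u} = (\cosh t)^{-1}$.  We have $t \neq 0$, because no entry of $\gamma$ vanishes.  This proves the last assertion, and shows that the final bound for $b_{j,u}^2$ in (\ref{bu}) also holds at real places.

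The entries and the determinant of $\gamma$ are, up to sign, the ratios of the other five Pl\"ucker coordinates to $p_{1j}$.  Hence $\max(1, |\gamma|_w)^2 \gg |p|_w / |p_{1j}|_w$, with constant one at finite places.  The bound for $b_j$ now follows from the product formula.
\end{proof}

Define
\[
b(\LL) = \min \big( b_2(\LL), \max( b_3(\LL), b_4(\LL) ) \big).
\]
We claim that
\begin{equation}
\label{claim}
b(\LL) < 1 \quad \text{and} \quad b(\LL) \ll \Ht(\LL)^{-1/4}.
\end{equation}
As $F \neq \Q$, there is a real place other than $v$.  The existence of $\LL$ implies that two of the $W_i$ are positive there and two are negative, so $W_1 \oplus W_j$ is definite there for exactly one $j$.  At least two of the $b_j$ are therefore less than one, which gives the first inequality.

For the second, put $D_j = d_1 d_j p_{1j} \bar p_{1j}$.  Taking the determinant of $\gamma$ shows that $D_j$ is also equal to $d_i d_{i'} p_{ii'} \bar p_{ii'}$, where $i$ and $i'$ are the remaining indices.  The vector $(0, p_{12}, p_{13}, p_{14})$ lies in $\LL$ and so is isotropic, which gives
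\[
D_2 + D_3 + D_4 = 0.
\]
The two largest of the $|D_j|_v$ are therefore comparable.  Because $v$ does not split in $E$, we have $|D_j|_v \asymp |p_{1j}|_v^2 \asymp |p_{ii'}|_v^2$.  It follows that $|p_{1j}|_v \asymp |p|_v$ for at least two values of $j$.  For these we have $b_j \ll \Ht(\LL)^{-1/4}$ by Lemma \ref{local}, and this proves (\ref{claim}).

Let $\kappa'$ be the sum of $J_\LL$ over the generic $\LL$ with $b(\LL) = b_2(\LL)$, and let $\kappa''$ be the sum over the other generic $\LL$.  Then
\[
\| \kappa' \|_2, \ \| \kappa'' \|_3, \ \| \kappa'' \|_4 \le \sum_{\LL \text{ generic}} b(\LL)^n.
\]
The number of points of $\mathbb P^5(E)$ of height at most $X$ is $O(X^6)$, so by (\ref{claim}) the right hand side converges for $n \ge 25$.  It is independent of $k$, and tends to zero as $n \to \infty$ by dominated convergence.  This completes the proof of Proposition \ref{wick}, and with it those of Theorems \ref{main} and \ref{tower}.

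\end{document}
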